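\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,stmaryrd,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\He}{\mathbb H^n}
\newcommand{\M}{\mathbf M}
\newcommand{\m}{\mathbf m}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\spt}{\operatorname{spt}}

\title[Isoperimetric inequalities for currents in Heisenberg groups]
{The deformation theorem and isoperimetric inequalities for integral currents in Heisenberg groups}
\author{Claude}
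\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Federer--Fleming deformation theorem pushes a current in Euclidean space onto a grid while controlling its mass. We prove such a theorem in Heisenberg groups, in every dimension, for the currents dual to Rumin's complex. Above the middle dimension, the integral ones are carried by intrinsic $C^1$ submanifolds, which may be fractal. We deduce the isoperimetric inequality for integral cycles and, above the middle dimension, their approximation in mass by Lipschitz cycles. We also show that integral Rumin currents compute the integral homology of oriented contact manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric inequality of Federer and Fleming \cite{FF} says that an integral $m$-cycle $T$ in $\R^N$, $1\le m<N$, bounds an integral current $S$ with
\begin{equation}\label{euclid}
\M(S)\le C\,\M(T)^{(m+1)/m}.
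\end{equation}
For $m=N-1$ this is the geometric form of the Gagliardo--Nirenberg inequality. In Heisenberg groups, Baldi, Franchi and Pansu \cite{BFP} proved Gagliardo--Nirenberg inequalities for forms of all degrees. These are estimates on primitives with real coefficients. Here we treat the problem with integer coefficients, in which the primitive has to be a surface.

\subsection{The Euclidean theory}

Inequality \eqref{euclid} comes from the deformation theorem \cite[4.2.9]{Fed}. Given $\eps>0$, a normal current can be written as $T=P+\partial S+R$, where $P$ is a combination of faces of the cubical grid of mesh $\eps$ and
$$
\M(P)\le C\big(\M(T)+\eps\M(\partial T)\big),\quad \M(S)\le C\eps\M(T),\quad \M(R)\le C\eps\M(\partial T).
$$
If $T$ is integral, so are $P$, $R$ and $S$. The same theorem underlies the approximation of integral currents by Lipschitz chains, and the fact that they compute singular homology. The classical proof uses radial projections. White \cite{White} gave a version in which the coefficients of $P$ are the intersection numbers of $T$ with a randomly translated dual grid.

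\subsection{The Heisenberg setting}

Let $\He$ be the Heisenberg group of dimension $N=2n+1$, and let $(E_0^*,d_c)$ be Rumin's complex \cite{Rumin}. Under the dilations $\delta_\lambda$, the covectors of $E_0^m$ have weight
$$
\ell(m):=m\quad\text{if }m\le n,\qquad \ell(m):=m+1\quad\text{if }m>n.
$$
Franchi, Serapioni and Serra Cassano \cite{FSSC} defined currents by duality with this complex and introduced rectifiable ones (see Section \ref{notations}). For $m\le n$, integral $m$-currents are horizontal Federer--Fleming currents. For $m>n$ they are carried by level sets of maps with continuous horizontal derivatives, and their mass is comparable to the $(m+1)$-dimensional spherical measure, counted with multiplicity.

Two obstacles block the classical proof. These level sets may have fractional Euclidean dimension \cite{KSC}, so they cannot be pushed forward by Euclidean projections. Moreover, in dimension $n+1$ the boundary operator has order two, so cutting a current usually creates a boundary of infinite mass (see \cite{Can,AC} on slicing in this dimension). Julia and Pansu \cite{JP} point out the lack of a deformation theorem in Carnot groups, and prove the flat compactness of real normal currents without one.

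For $m<n$, the isoperimetric inequality follows from \cite{BWY,WY} and from the comparison with metric currents in \cite{FP}; for Legendrian currents in contact manifolds see \cite{Orr}. For $m=2n$ it is the inequality for sets of finite perimeter \cite{Pansu,GN}. The work closest to ours is that of Young \cite{Young1,Young2}. Confirming a conjecture of Gromov, he found the filling exponents, in all dimensions, of \emph{Euclidean Lipschitz} cycles for a left-invariant \emph{Riemannian} metric. This does not cover intrinsic cycles, whose Riemannian mass may be infinite.

Our first result settles the remaining range $n\le m<2n$. The proof works in all dimensions.

\begin{theorem}\label{iso}
Let $1\le m\le 2n$. There is $C>0$ such that every integral $m$-cycle $T$ in $\He$ is the boundary of an integral current $S$ satisfying
\begin{itemize}
\item[i)] $\M(S)\le C\,\M(T)^{(m+1)/m}$ if $m<n$;
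\item[ii)] $\M(S)\le C\,\M(T)^{(n+2)/n}$ if $m=n$;
\item[iii)] $\M(S)\le C\,\M(T)^{(m+2)/(m+1)}$ if $m>n$.
\end{itemize}
Moreover, $\spt S$ lies within distance $C\,\M(T)^{1/\ell(m)}$ of $\spt T$.
\end{theorem}

Dilations show that no other exponents are possible. Theorem \ref{iso} follows from a deformation theorem. In Section \ref{simplices} we construct a periodic array of Lipschitz simplices whose faces of dimension at most $n$ are horizontal. A \emph{cellular chain of mesh $\eps$} is a finite real combination $P$ of faces of one left translate of this array, dilated by $\eps$. We write $|P|$ for the sum of the absolute values of its coefficients. In dimension $m$ one has $\M(P)\le C\eps^{\ell(m)}|P|$.

\begin{theorem}\label{deform}
There is $C>0$ such that, for every normal $m$-current $T$ in $\He$, $0\le m\le 2n+1$, and every $\eps>0$, we can write
$$
T=P+\partial S+R,
$$
where $P$ is a cellular chain of mesh $\eps$, the currents $R$ and $S$ are normal, and
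\begin{itemize}
\item[i)] $|P|\le C\eps^{-\ell(m)}\M(T)$ and $|\partial P|\le C\eps^{-\ell(m-1)}\M(\partial T)$; in particular $\M(P)\le C\M(T)$ and $\M(\partial P)\le C\M(\partial T)$;
\item[ii)] $\M(S)\le C\eps^{\ell(m+1)-\ell(m)}\M(T)$ and $\M(R)\le C\eps^{\ell(m)-\ell(m-1)}\M(\partial T)$;
\item[iii)] $P$ and $S$ are supported within distance $C\eps$ of $\spt T$, and $\partial P$ and $R$ within distance $C\eps$ of $\spt\partial T$;
\item[iv)] if $T$ is integral, then $P$ has integer coefficients and $R$, $S$ are integral.
\end{itemize}
\end{theorem}

Franchi and Pansu \cite{FP} suggest defining integral currents of dimension $m>n$ as flat limits of currents of integration with bounded normal mass. By Theorem \ref{deform}, every integral current in the sense of \cite{FSSC} is such a limit of Lipschitz chains. For cycles we can also make the masses converge. In codimension one this is the Meyers--Serrin type theorem of \cite{FSSC96}.

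\begin{theorem}\label{approx}
Let $n<m\le 2n$ and let $T$ be an integral $m$-cycle in $\He$. There are Euclidean Lipschitz cycles $T_i$ with integer coefficients, and integral currents $S_i$, such that
$$
T-T_i=\partial S_i,\qquad \M(S_i)\to0,\qquad \M(T_i)\to\M(T).
$$
\end{theorem}

\begin{theorem}\label{contact}
Let $M$ be an oriented contact manifold of dimension $2n+1$.
\begin{itemize}
\item[i)] The homology of the complex of integral Rumin currents in $M$ is isomorphic to the singular homology $H_*(M;\Z)$.
\item[ii)] Suppose that $M$ is closed, fix norms on its Rumin bundles, and let $1\le m\le 2n$. There are $\eta,C>0$ such that every integral $m$-cycle $T$ with $\M(T)<\eta$ bounds an integral current $S$ with $\M(S)\le C\M(T)^{\ell(m+1)/\ell(m)}$.
\end{itemize}
\end{theorem}

From Young \cite{Young2} we borrow the idea of intersecting a cycle with horizontal cells at all dyadic scales, and from White \cite{White} the averaging over translations. Young's process can stop at a smallest scale. Ours cannot, and we have to show that the discretizations of $T$ converge to $T$. For this we use the central observation of \cite{BFP}: the symbol of $d_c$ is injective, because its kernel is invariant under the symplectic group, which acts irreducibly on $E_0^h$. In \cite{BFP} this turns closed forms into divergence-free fields. Here it forces the limit of the discretizations to be the identity (Theorem \ref{limit}). The fillings are then mass-convergent series of Lipschitz chains, so no closure theorem is needed.

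Section \ref{notations} contains the definitions, and Section \ref{simplices} the construction of the cells. In Section \ref{analytic} we study the flux of a current through a simplex. Section \ref{algebra} is devoted to Theorem \ref{limit}. The four theorems above are proved in Sections \ref{proofdeform}--\ref{proofcontact}, and Section \ref{final} gives a consequence for flat convergence.

\section{Notations and definitions}\label{notations}

We identify $\He$ with $\R^n\times\R^n\times\R$, with the product
$$
(x,y,t)(x',y',t')=\big(x+x',\,y+y',\,t+t'+\tfrac12(x\cdot y'-y\cdot x')\big).
$$
The identity is $e$, the contact form is $\theta=dt-\frac12(x\cdot dy-y\cdot dx)$, and $\mathfrak h_1=\ker\theta$ is the horizontal layer. The volume form $dV$ induces the Lebesgue measure, which is bi-invariant. Vectors and covectors are always read in a left-invariant frame. We put $Q=2n+2$. The distance $d$ is the Carnot--Carath\'eodory one, and $A_r$ is the closed $r$-neighbourhood of a set $A$. Unless otherwise stated, ``Lipschitz'' refers to the Euclidean distance.

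For $h\le n$, $E_0^h$ is the space of primitive horizontal $h$-covectors. It is a complement, in degree $h$, of the ideal $\mathcal I$ generated by $\theta$ and $d\theta$. For $h>n$, $E_0^h$ consists of the covectors $\xi$ with $\theta\wedge\xi=0=d\theta\wedge\xi$. We fix arbitrary norms on these spaces. The letter $C$ denotes constants that depend only on $n$ and on these norms. We use the following facts \cite{Rumin,BFP}.
\begin{itemize}
\item[(R1)] If $h<n$, then $d_c\alpha-d\alpha\in\mathcal I$. If $h=n$, then $d_c\alpha=d(\alpha+\theta\wedge\beta)$ for a suitable $\beta$. If $h>n$, then $d_c=d$. The complex is exact in positive degrees.
\item[(R2)] The wedge product is a perfect pairing between $E_0^h$ and $E_0^{N-h}$. For $h\le n$, the annihilator of $E_0^{N-h}$ among all $h$-covectors is the part of degree $h$ of $\mathcal I$. If $\omega$ has compact support, then $\int d_c\alpha\wedge\omega=(-1)^{h+1}\int\alpha\wedge d_c\omega$.
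\item[(R3)] The group $Sp_{2n}(\R)$ acts on $\He$ by automorphisms that commute with $d_c$, and it acts irreducibly on each $E_0^h$.
\end{itemize}

An \emph{$m$-current} in an open set $\Omega$ is a continuous linear functional $T$ on $\D(\Omega,E_0^m)$, and $\partial T:=T\circ d_c$. Currents of dimension $-1$ or $N+1$ are zero. Throughout the paper
$$
h:=N-m,\qquad\text{so that}\qquad \ell(h)+\ell(m)=Q.
$$
By (R2), $T(\omega)=\int\alpha\wedge\omega$ for a unique $E_0^h$-valued distribution $\alpha$, the \emph{form of $T$}. The form of $\partial T$ is $(-1)^{h+1}d_c\alpha$. If $\alpha$ is a measure, $\|T\|$ denotes the total variation of $T$, and $\M(T):=\|T\|(\Omega)$. We call $T$ \emph{locally normal} if the forms of $T$ and $\partial T$ are Radon measures, and \emph{normal} if in addition $T$ has compact support.

Let $1\le h\le n$. An \emph{$\mathbb H$-regular submanifold} $\Sigma$ of codimension $h$ is locally a set $\{f=0\}$, where $f$ is $\R^h$-valued, $f$ and its horizontal differential $d_Hf$ are continuous, and
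$$
\nu_f:=d_Hf^1\wedge\dots\wedge d_Hf^h\neq0 .
$$
Near each point of $\Sigma$ there are orthonormal commuting vectors $V_1,\dots,V_h\in\mathfrak h_1$ with $\det(V_if^j)\ne0$. Let $\mathbb V$ be the subgroup they generate, and $\mathbb W$ its orthogonal complement. Then $\Sigma$ is locally a graph $\{w\phi(w)\}$, with $\phi$ a continuous map from an open subset of $\mathbb W$ to $\mathbb V$. If $\sigma$ is the suitably normalized spherical measure of dimension $m+1$, then
\begin{equation}\label{area}
\int_\Sigma g\,d\sigma=\int \Big(g\,\frac{|\nu_f|}{|\det(V_if^j)|}\Big)(w\phi(w))\,dw
\end{equation}
for $g$ supported in this graph; see \cite{FSSC,CM} and \cite[Theorem 1.3]{Vit}. A Borel set $A\subset\Sigma$ of finite measure, cooriented by $f$, defines the current
$$
\cur A(\omega):=\int_A\frac{\nu_f\wedge\omega}{|\nu_f|\,dV}\,d\sigma .
$$
If $f$ is of class $C^1$, this is the usual integration over $A$ \cite[Proposition 1.9]{Vit}.

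\begin{lemma}\label{levels}
Let $f$ be as above, and suppose that $f_i\to f$ and $d_Hf_i\to d_Hf$ locally uniformly. Then the currents $\cur{\{f_i=0\}}$ and their total variations converge locally weakly to $\cur{\Sigma}$ and $\|\cur\Sigma\|$. The $f_i$ can be chosen smooth, and $\partial\cur\Sigma=0$ in the domain of $f$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, the maps $v\mapsto f_i(wv)$ converge in $C^1$, uniformly in $w$. By the inverse function theorem, $\{f_i=0\}$ is eventually the graph of a map $\phi_i$, and $\phi_i\to\phi$ uniformly. The convergence now follows from \eqref{area}. Convolution of $f$ on the left with mollifiers gives smooth $f_i$. Their zero sets have no boundary, by (R1) and Stokes' theorem.
\end{proof}

\begin{definition}\label{rect}
An \emph{elementary $m$-current} is a current $\cur A$ of finite mass, where $A$ is a bounded Borel subset of
\begin{itemize}
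\item an oriented $C^1$ submanifold of dimension $m$, on whose tangent planes $\theta$ and $d\theta$ vanish at the points of $A$, if $m\le n$;
\item a cooriented $\mathbb H$-regular submanifold of codimension $h$, if $n<m<N$;
\item $\He$, with either orientation, if $m=N$.
\end{itemize}
A current is \emph{integer rectifiable} if it is a countable sum of elementary currents $T_i$ such that $\sum_i\|T_i\|$ is locally finite. It is \emph{locally integral} if it and its boundary are integer rectifiable, and \emph{integral} if in addition it has compact support.
\end{definition}

Two submanifolds of the same kind have the same tangent plane at almost every point of their intersection. So an integer rectifiable current can also be written as $\sum_ia_i\cur{A_i}$ with $a_i\in\Z$ and disjoint sets $A_i$, which is the usual definition \cite{FSSC,Vit}.

\section{Basic facts on simplices in Heisenberg groups}\label{simplices}

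\begin{definition}
A Lipschitz singular simplex $s:\Delta^q\to\He$ is \emph{admissible} if its restriction to each face of dimension at most $n$ is Lipschitz for $d$.
\end{definition}

Faces, left translates and dilates of admissible simplices are admissible. We use the same letter for a simplex, its image and its current of integration. Let $\vec s=\partial_1s\wedge\dots\wedge\partial_qs$, let $|\vec s\,|$ be its norm as a functional on $E_0^q$, and put $\m(s):=\int_{\Delta^q}|\vec s\,|$. Then
$$
\M(s)\le\m(s),\qquad \m(p\,\delta_\lambda s)=\lambda^{\ell(q)}\m(s)\quad\text{for }p\in\He .
$$

\begin{lemma}\label{stokes}
Let $s$ be an admissible $q$-simplex.
\begin{itemize}
\item[i)] If $\omega$ is a smooth section of $E_0^{q-1}$, then $\int_sd_c\omega=\int_{\partial s}\omega$.
\item[ii)] The current $s$ is a sum of elementary currents whose masses add up to $\m(s)$.
\end{itemize}
Admissibility is not needed in i) if $q>n+1$, nor in ii) if $q>n$.
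\end{lemma}

\begin{proof}
On a face of dimension at most $n$ we have $s^*\theta=0$ almost everywhere, hence also $s^*d\theta=0$. So i) follows from Stokes' theorem and (R1). When $q=n+1$, the term $\theta\wedge\beta$ vanishes on $\partial s$.

For ii), discard the points where $|\vec s\,|=0$. Up to a null set, the rest of $\Delta^q$ splits into countably many Borel sets on which $s$ agrees with a $C^1$ embedding. If $q\le n$, the images are elementary by the previous paragraph, and the case $q=N$ is clear. If $n<q<N$, the condition $|\vec s\,|\neq0$ implies $\nu_f\ne0$ for a local $C^1$ equation $f$ of the image. The image is therefore $\mathbb H$-regular near these points.
\end{proof}

Let $\Gamma=\Z^n\times\Z^n\times\frac12\Z$. This is a cocompact lattice, of index $2^Q$ in $\delta_{1/2}\Gamma$. Fix a bounded Borel set $F$ whose translates $F\gamma$, $\gamma\in\Gamma$, partition $\He$. A \emph{periodic chain} is a formal sum $\sum_{\gamma\in\Gamma}\gamma y_*$, where $y_*$ is a finite integer combination of admissible simplices.

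\begin{proposition}\label{zw}
There are a periodic $N$-chain $z=\sum_\gamma\gamma z_*$ and a periodic $(N+1)$-chain $w$ such that
$$
\partial z=0,\qquad \int_{z_*}dV=|F|,\qquad z-\delta_{1/2}z=\partial w .
$$
\end{proposition}

\begin{proof}
We use the extension theorem of Gromov \cite{Gromov} and Wenger--Young \cite{WY}: every $d$-Lipschitz map from a subset of $\R^n$ to $\He$ has a $d$-Lipschitz extension to $\R^n$.

Let $\mathcal A_*$ be the complex of finite admissible integer chains. By induction on $q$, we assign to each admissible $q$-simplex $s$ an admissible $(q+1)$-simplex $\kappa s$. Its first vertex is $e$, the opposite face is $s$, and for $q\ge1$ its other faces are the images under $\kappa$ of the faces of $s$. These data define a map on $\partial\Delta^{q+1}$. If $q+1\le n$, we extend it by the theorem just quoted. Otherwise any Lipschitz extension is admissible. Then $\partial\kappa+\kappa\partial$ is the identity in positive degrees, and $\partial\kappa s=s-e$ in degree zero.

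Since $\Gamma$ acts freely on simplices, $\mathcal A_*$ is a free resolution of $\Z$ over $\Z\Gamma$. So is the singular complex of $\He$, and therefore the inclusion is an equivariant homotopy equivalence. The periodic chains are the coinvariants of $\mathcal A_*$, so they compute $H_*(\Gamma\backslash\He;\Z)$.

Let $z$ represent the fundamental class. The cycle $\delta_{1/2}z$ is periodic as well. Its volume per period is $2^Q2^{-Q}|F|$, so it represents the same class.
\end{proof}

The array used in Theorem \ref{deform} consists of the simplices of $z$.

\section{Analytic facts}\label{analytic}

A kernel of type $a$ is a distribution that is homogeneous of degree $a-Q$ and smooth away from $e$. It is locally integrable if $a>0$. We need the homotopy formula of Baldi, Franchi and Pansu.

\begin{theorem}[\cite{BFP2}]\label{homotopy}
For each $h$ there are matrices $k$, $\tilde k$ of kernels of type $1$ or $2$ such that
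$$
\alpha=d_c(\alpha*k)+(d_c\alpha)*\tilde k\qquad\text{for all }\alpha\in\D(\He,E_0^h).
$$
\end{theorem}

For $h=0$ and $h=N$ one term is absent, and the formula comes from the fundamental solution of the sub-Laplacian.

As in \cite{BFP2,JP}, multiply $k$ and $\tilde k$ by a cut-off function supported in $B(e,r)$ and equal to $1$ near $e$. The resulting error is a convolution operator $J_r$. Its kernel is supported in $B(e,r)$, and it is smooth because it is made of derivatives of the discarded parts of $k$ and $\tilde k$. Thus every current in $\Omega$ satisfies, at distance more than $r$ from the complement of $\Omega$,
\begin{equation}\label{smoothing}
T=J_rT+\partial H_rT+\tilde H_r\partial T .
\end{equation}
Here $J_rT$ is smooth. The operators $H_r$ and $\tilde H_r$ are convolutions with integrable kernels, supported in $B(e,r)$, whose $L^1$ norms tend to $0$ with $r$.

Let $T$ be an $m$-current in $\Omega$ with form $\alpha$, and let $s$ be an admissible $h$-simplex. Put $\Omega_s:=\{p:ps\subset\Omega\}$. If $\alpha$ is smooth, the \emph{flux} of $T$ is the function
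$$
\Phi_s(T)(p):=\int_{ps}\alpha=\int_{\Delta^h}\langle\alpha(p\,s(u)),\vec s(u)\rangle\,du,\qquad p\in\Omega_s .
$$
The last expression is an average of right translates of components of $\alpha$. It therefore defines a distribution on $\Omega_s$ for any $T$. We extend $\Phi_s$ linearly to chains $s$. Clearly $\Phi_{\gamma s}(T)(p)=\Phi_s(T)(p\gamma)$. If $\alpha$ is a measure, or a locally integrable function, then so is the flux, and
\begin{equation}\label{fluxbound}
|\Phi_s(T)|(B)\le C\int_{\Delta^h}|\vec s(u)|\;\|T\|\big(B\,s(u)\big)\,du\qquad\text{for Borel }B\subset\Omega_s .
\end{equation}
By Lemma \ref{stokes} and the density of smooth forms, every admissible $(h+1)$-simplex $s$ satisfies
\begin{equation}\label{fluxstokes}
\Phi_s(\partial T)=(-1)^{h+1}\Phi_{\partial s}(T).
\end{equation}

\begin{lemma}\label{fluxcont}
If $T$ is locally normal, then $\Phi_s(T)\in L^1_{\rm loc}(\Omega_s)$. If $T_i\to T$ weakly and $\|T_i\|+\|\partial T_i\|$ is locally bounded, uniformly in $i$, then $\Phi_s(T_i)\to\Phi_s(T)$ in $L^1_{\rm loc}(\Omega_s)$.
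\end{lemma}

\begin{proof}
On a compact subset of $\Omega_s$ and for small $r$, \eqref{smoothing} and \eqref{fluxstokes} give
$$
\Phi_s(T)=\Phi_s(J_rT)\pm\Phi_{\partial s}(H_rT)+\Phi_s(\tilde H_r\partial T).
$$
The three currents on the right have locally integrable forms, which proves the first claim. Write the same identity for $T_i-T$. By \eqref{fluxbound}, the last two terms are small in $L^1$ when $r$ is small, uniformly in $i$. For fixed $r$, the first term tends to $0$ uniformly.
\end{proof}

\begin{proposition}\label{integer}
If $T$ is integer rectifiable, then $\Phi_s(T)$ is a locally integrable function with integer values.
\end{proposition}

\begin{proof}
The class of such functions is closed under local convergence in total variation. By \eqref{fluxbound} we may thus assume that $T=\cur A$ is elementary.

\medskip\noindent\textbf{Case 1: $A$ lies in a $C^1$ submanifold.}
Let $\vec A$ be the unit tangent $m$-vector and $\mathcal H^m$ the measure on $A$, both for a left-invariant Riemannian metric. Let $\hat\alpha$ be the measure with values in all $h$-covectors that represents integration over $A$ on all $m$-forms.

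If $m\le n$, then $\theta$ and $d\theta$ vanish on $A$, so $\hat\alpha$ takes values in $E_0^h$ and equals $\alpha$. If $m>n$, then $\alpha-\hat\alpha$ takes values in $\mathcal I$ by (R2), and $\mathcal I$ vanishes on $\vec s$. In both cases
$$
\langle\alpha,\vec s(u)\rangle=\pm\, dV\big(\vec A\wedge\vec s(u)\big)\,\mathcal H^m\res A ,
$$
with a sign that depends only on $m$ and $n$. Since the adjoint action has determinant one, this density is, up to a fixed sign, the Jacobian of the Lipschitz map
$$
\Psi:A\times\Delta^h\to\He,\qquad\Psi(x,u)=x\,s(u)^{-1}.
$$
So $\Phi_s(T)$ is the image under $\Psi$ of its signed Jacobian. By the area formula it is an integer-valued function.

\medskip\noindent\textbf{Case 2: $A$ lies in an $\mathbb H$-regular submanifold.}
Now $h\le n$. We may assume that $A$ is relatively compact in an open set $U$ in which the submanifold is $\Sigma=\{f=0\}$. By Lemma \ref{levels}, Case 1 and Lemma \ref{fluxcont}, the flux of $\cur\Sigma$ through any admissible $h$-simplex is integer-valued where it is defined.

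The set $A$ can be approximated in $\sigma$-measure by sets $\Sigma\cap O$, where $O\Subset U$ is open and $\sigma(\Sigma\cap\partial O)=0$. So we may take $A=\Sigma\cap O$. Subdivide $s$ into simplices $s_i$ of diameter less than $\eta$, with signs $\pm$ given by the orientations. They are admissible because $h\le n$. Choose $q_i\in s_i$. For small $\eta$, the function
$$
G_\eta(p):=\sum_i\pm\,\mathbf 1_O(pq_i)\,\Phi_{s_i}(\cur\Sigma)(p)
$$
is well defined and integer-valued. If exactly one of the points $pq_i$ and $p\,s_i(u)$ lies in $O$, then $p\,s_i(u)\in(\partial O)_\eta$. Hence the total variation of $G_\eta-\Phi_s(\cur A)$ is at most $C\,\m(s)\,\sigma(\Sigma\cap(\partial O)_\eta)$, which tends to $0$ with $\eta$.
\end{proof}

\section{Main algebraic step}\label{algebra}

Fix $\eps>0$ and put
$$
\eps_j=2^{-j}\eps,\qquad z_j=\delta_{\eps_j}z,\qquad w_j=\delta_{\eps_j}w,\qquad\text{so that}\quad z_j-z_{j+1}=\partial w_j .
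$$
The symbol $\fint$ denotes the mean over $p\in\delta_\eps F$.

Let $T$ be a locally normal $m$-current in $\Omega$. The chains $z_j$ and $w_j$ have countably many faces. Hence, for almost every $p$, the fluxes $\Phi_s(T)(p)$ are defined, and satisfy \eqref{fluxstokes}, for all these faces with $ps\subset\Omega$. They form a cochain, and we take its cap product with chains. For a $q$-simplex $s$, let $s'$ be the face spanned by the vertices $0,\dots,h$, and $s''$ the face spanned by the vertices $h,\dots,q$. We set
$$
T\cap_ps:=\Phi_{s'}(T)(p)\cdot ps''
$$
if $ps\subset\Omega$, and $T\cap_ps:=0$ otherwise. The boundary formula for the cap product \cite[Section 3.3]{Hatcher} and \eqref{fluxstokes} give, when $ps\subset\Omega$,
\begin{equation}\label{cap}
T\cap_p\partial s=(-1)^h\big(\partial(T\cap_ps)-(\partial T)\cap_ps\big).
\end{equation}
This is an identity between singular chains, and by Lemma \ref{stokes} also between currents. In particular, $T\mapsto T\cap_pz_j$ commutes with $\partial$ away from the complement of $\Omega$.

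The chains $T\cap_pz_j$ are the discretizations of $T$. The aim of this section is to prove that they converge to $T$.

\begin{theorem}\label{limit}
If $T$ is locally normal in $\Omega$ and $\omega\in\D(\Omega,E_0^m)$, then
$$
\lim_{j\to\infty}\fint\big|(T\cap_pz_j)(\omega)-T(\omega)\big|\,dp=0 .
$$
\end{theorem}

We need two lemmas. The first one counts cells. We write $s(0)$ for the first vertex of $s$.

\begin{lemma}\label{count}
Let $y$ be a periodic chain and write $\delta_{\eps_j}y=\sum a_ss$. There is $C=C(y)$ such that, for every Borel set $B$ with $B_{C\eps_j}\subset\Omega$,
$$
\fint\sum_{s\,:\,ps(0)\in B}|a_s|\,|\Phi_{s'}(T)(p)|\,dp\le C\eps_j^{-\ell(m)}\,\|T\|(B_{C\eps_j}).
$$
\end{lemma}

\begin{proof}
It suffices to treat one orbit $\{\gamma s:\gamma\in\delta_{\eps_j}\Gamma\}$. The sets $(\delta_\eps F)\gamma$ cover $\He$ exactly $2^{jQ}$ times, and $|\delta_\eps F|=\eps^Q|F|$. So the mean is a constant multiple of
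$$
\eps_j^{-Q}\int_{Bs(0)^{-1}}|\Phi_{s'}(T)(p)|\,dp .
$$
Now apply \eqref{fluxbound}, with $\m(s')\le C\eps_j^{\ell(h)}$ and $\operatorname{diam}s\le C\eps_j$, and recall that $\ell(h)-Q=-\ell(m)$.
\end{proof}

The second lemma rests on the argument of \cite[Section 5]{BFP}.

\begin{lemma}\label{schur}
Let $\Theta_h$ be linear endomorphisms of the vector spaces $E_0^h$, $0\le h\le N$. Suppose that $\Theta_N$ is the identity and that $d_c\Theta_h\alpha=\Theta_{h+1}d_c\alpha$ for all smooth forms $\alpha$. Then every $\Theta_h$ is the identity.
\end{lemma}

\begin{proof}
For $h<N$, consider the subspace
$$
\mathcal N_h:=\{\xi\in E_0^h:\ d_c(u\xi)=0\text{ for all smooth functions }u\}.
$$
It is invariant under $Sp_{2n}(\R)$ by (R3). It is not all of $E_0^h$, since otherwise $d_c$ would vanish in degree $h$, whereas nonzero constant forms of degree $h+1$ are closed and hence exact. By irreducibility, $\mathcal N_h=\{0\}$.

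If $\Theta_{h+1}$ is the identity, the hypothesis applied to $\alpha=u\xi$ gives $\Theta_h\xi-\xi\in\mathcal N_h$. The lemma follows by descending induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Write $z_*=\sum_la_ls_l$. By (R2), there is a unique endomorphism $\Theta_h$ of $E_0^h$ such that
$$
\Theta_h\xi\wedge\zeta=\frac1{|F|}\Big(\sum_la_l\int_{s_l'}\xi\int_{s_l''}\zeta\Big)\,dV
$$
for all left-invariant $\xi\in E_0^h$ and $\zeta\in E_0^m$.

Suppose first that the form $\alpha$ of $T$ is smooth. For large $j$,
$$
(T\cap_pz_j)(\omega)=\sum_{\gamma\in\delta_{\eps_j}\Gamma}\sum_la_l\int_{p\gamma\delta_{\eps_j}s_l'}\alpha\int_{p\gamma\delta_{\eps_j}s_l''}\omega .
$$
Freeze the coefficients of $\alpha$ and $\omega$ at $p\gamma$. Since $\ell(h)+\ell(m)=Q$, the inner sum equals
$$
\eps_j^Q|F|\,\frac{\Theta_h\alpha\wedge\omega}{dV}(p\gamma)+O(\eps_j^{Q+1}),
$$
and only $O(\eps_j^{-Q})$ values of $\gamma$ contribute. The sets $p\gamma\,\delta_{\eps_j}(F^{-1})$ partition $\He$ and have volume $\eps_j^Q|F|$. So we have Riemann sums, and
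$$
(T\cap_pz_j)(\omega)\to\int\Theta_h\alpha\wedge\omega\qquad\text{uniformly in }p .
$$
Because $T\mapsto T\cap_pz_j$ commutes with $\partial$, we get $d_c\Theta_h=\Theta_{h+1}d_c$ in the limit. Also $\Theta_N$ is the identity, since $\int_{z_*}dV=|F|$. By Lemma \ref{schur}, $\Theta_h$ is the identity. This proves the theorem for smooth currents.

In general, fix $\eta>0$. By \eqref{smoothing}, in a fixed neighbourhood of $\spt\omega$ we can write $T=T_0+\partial T_1+T_2$, where $T_0$ is smooth and $\M(T_1)+\M(T_2)<\eta$. Here $T_2$ is locally normal because $\partial T_2=\partial T-\partial T_0$, and $T_1$ is locally normal because $\partial T_1=T-T_0-T_2$. For large $j$ and almost every $p$,
$$
(T\cap_pz_j)(\omega)=(T_0\cap_pz_j)(\omega)+(T_1\cap_pz_j)(d_c\omega)+(T_2\cap_pz_j)(\omega).
$$
By Lemma \ref{count}, the last two terms are bounded in the mean by $C\eta(\|\omega\|_\infty+\|d_c\omega\|_\infty)$. The same bound holds for $|T(\omega)-T_0(\omega)|$. Let $j\to\infty$ and then $\eta\to0$.
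\end{proof}

\section{Proof of Theorems \ref{iso} and \ref{deform}}\label{proofdeform}

We prove a local statement, which will also replace slicing in the later sections.

\begin{proposition}\label{local}
There is $C>0$ with the following property. Let $T$ be a locally normal $m$-current in $\Omega$. Let $K$ be compact with $K_{4r}\subset\Omega$, and let $0<\eps\le r/(2C)$. Put
$$
\rho=d(\cdot,K),\qquad\mu=\|T\|(K_{3r}),\qquad\mu'=\|\partial T\|(K_{3r}).
$$
Then there is $\tau\in(r,2r)$ such that, with $U=\{\rho<\tau\}$,
\begin{equation}\label{localid}
T\res U+E=P+\partial S+R,\qquad(\partial T)\res U+E'=P'+\partial R ,
\end{equation}
where $P$ and $P'$ are cellular chains of mesh $\eps$, and
\begin{itemize}
\item[i)] $|P|\le C\eps^{-\ell(m)}\mu$, $\ \M(S)\le C\eps^{\ell(m+1)-\ell(m)}\mu$ and $\M(E)\le C\mu\,\eps/r$;
\item[ii)] $P$, $S$ and $E$ are supported in $(\spt T)_{C\eps}\cap K_{3r}$, and $E$ is also supported in $\{|\rho-\tau|\le C\eps\}$;
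\item[iii)] the same holds for $P'$, $R$, $E'$, with $\partial T$, $m-1$, $\mu'$ in place of $T$, $m$, $\mu$;
\item[iv)] if $T$ is locally integral, then $P$ and $P'$ have integer coefficients, $E$ and $E'$ are integer rectifiable, and $R$, $S$ and $T\res U+E$ are integral.
\end{itemize}
\end{proposition}

\begin{proof}
Let $C_0$ be a large geometric constant. We have
$$
\int_r^{2r}\sum_{j\ge0}\|T\|(\{|\rho-\tau|\le 2C_0\eps_j\})\,d\tau\le8C_0\eps\mu,
$$
and the same for $\partial T$. So we can fix $\tau\in(r,2r)$ such that
\begin{equation}\label{tau}
\sum_{j\ge0}\|T\|(\{|\rho-\tau|\le2C_0\eps_j\})\le C\mu\,\eps/r ,
\end{equation}
together with the analogous bound for $\partial T$. In particular, neither $\|T\|$ nor $\|\partial T\|$ charges $\{\rho=\tau\}$.

Given $p$ and a chain $y$, let $y^\tau$ be obtained from $y$ by keeping only the simplices with $ps(0)\in U$. Define finite chains $b_j$ by
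$$
z_j^\tau-z_{j+1}^\tau=\partial(w_j^\tau)+b_j .
$$
Suppose that $|\rho(ps(0))-\tau|>C_0\eps_j$. Then $s$ and the simplices of $w_j$ that have $s$ as a face are either all kept or all discarded, so $s$ does not occur in $b_j$. Moreover, the coefficients of $b_j$ are bounded by those of $\delta_{\eps_j}y$ for a fixed periodic chain $y$. Put
$$
P=T\cap_pz_0^\tau,\qquad S=-(-1)^h\sum_{j\ge0}T\cap_pw_j^\tau,\qquad E=\sum_{j\ge0}T\cap_pb_j .
$$
Define $P'$, $R$, $E'$ by the same formulas, with $\partial T$ and $h+1$ in place of $T$ and $h$.

We estimate each series by adding up $|a|\,\m(s)$ over all its terms $as$. A $q$-simplex of generation $j$ has $\m(s)\le C\eps_j^{\ell(q)}$. By Lemma \ref{count}, the mean of $|P|$ is at most $C\eps^{-\ell(m)}\mu$. The mean of the series for $S$ is at most
$$
C\mu\sum_j\eps_j^{\ell(m+1)-\ell(m)}\le C\eps^{\ell(m+1)-\ell(m)}\mu .
$$
By Lemma \ref{count} and \eqref{tau}, the mean of the series for $E$ is at most $C\mu\eps/r$. The same estimates apply to $\partial T$. Hence all the series converge in mass for almost every $p$. By Chebyshev's inequality, i) and its analogue in iii) hold for $p$ in a subset of $\delta_\eps F$ of relative measure at least $1/2$. The assertions on supports hold for almost every $p$, since the flux through a simplex that misses $\spt T$ is zero.

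By \eqref{cap},
\begin{multline*}
T\cap_pz_j^\tau-T\cap_pz_{j+1}^\tau\\
=(-1)^h\partial(T\cap_pw_j^\tau)+(-1)^{h+1}(\partial T)\cap_pw_j^\tau+T\cap_pb_j .
\end{multline*}
Summing over $j$, we see that for almost every $p$
\begin{equation}\label{telescope}
T\cap_pz_j^\tau\to P+\partial S+R-E\qquad\text{weakly.}
\end{equation}

We now identify this limit. Let $\omega$ be a test form and let $\eta>0$ be small. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $\{\rho\le\tau-\eta\}$ and to $0$ on $\{\rho\ge\tau+\eta\}$. For large $j$, the difference
$$
(T\cap_pz_j^\tau)(\omega)-(T\cap_pz_j)(\chi\omega)
$$
involves only simplices with $|\rho(ps(0))-\tau|\le2\eta$. By Lemma \ref{count}, it is bounded in the mean by $C\|\omega\|_\infty\|T\|(\{|\rho-\tau|\le3\eta\})$. This also bounds $|T(\chi\omega)-(T\res U)(\omega)|$, and it tends to $0$ with $\eta$. By Theorem \ref{limit}, $(T\cap_pz_j^\tau)(\omega)$ converges in the mean to $(T\res U)(\omega)$.

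Using a countable dense set of test forms, we conclude that the limit in \eqref{telescope} is $T\res U$ for almost every $p$. This is the first identity in \eqref{localid}. The second is the same identity for the cycle $\partial T$.

Finally, let $T$ be locally integral. By Proposition \ref{integer}, all the coefficients above are integers for almost every $p$. By Lemma \ref{stokes} ii) and the convergence of the series, $S$, $R$, $E$ and $E'$ are integer rectifiable. By \eqref{localid}, so are $\partial S$, $\partial R$ and $\partial(T\res U+E)=\partial P+\partial R$.
\end{proof}

\begin{remark}\label{extra}
The point $p$ can be chosen freely in a set of relative measure $1/2$. So we may impose any one of the following further conditions.
\begin{itemize}
\item[a)] If $m<N$, then $\spt P$ avoids a given point $x$. Indeed, the cells of dimension $m$ are Lebesgue null, so $x$ lies on one of their translates only for a null set of $p$.
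\item[b)] Given a Borel set $B$, the cells of $P$ that meet $B$ contribute at most $C\eps^{-\ell(m)}\|T\|(B_{C\eps})$ to $|P|$. This follows from Lemma \ref{count}.
\item[c)] Fix $K$, $r$ and $\eps$. Let $T_i\to0$ weakly, where the $T_i$ are locally integral and $\|T_i\|+\|\partial T_i\|$ is locally bounded, uniformly in $i$. Then $P=0$ for large $i$. Indeed, only finitely many fluxes are involved, so the mean of the integer $|P|$ tends to $0$ by Lemma \ref{fluxcont}.
\end{itemize}
\end{remark}

\begin{proof}[Proof of Theorem \ref{deform}]
Apply Proposition \ref{local} with $\Omega=\He$, $K=\spt T$ and $r$ large compared with $\eps$. Then $T\res U=T$, and $E=E'=0$ by the assertions on supports. The truncation has no effect, so $P=T\cap_pz_0$. By \eqref{cap}, $\partial P=P'$ as singular chains. The currents $R$ and $S$ are normal by \eqref{localid}, and i)--iv) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
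We may assume $T\ne0$. Apply Theorem \ref{deform} with $\eps^{\ell(m)}=2C\M(T)$. Then $R=0$ because $\partial T=0$, and $P=0$ because $|P|$ is an integer less than $1$. Hence $T=\partial S$, with
$$
\M(S)\le C\eps^{\ell(m+1)-\ell(m)}\M(T)\le C\,\M(T)^{\ell(m+1)/\ell(m)} .
$$
The bound on the support is Theorem \ref{deform} iii).
\end{proof}

\section{Proof of Theorem \ref{approx}}\label{proofapprox}

Here $\ell(m)=m+1$ and $\ell(m+1)=m+2$. Fix a small $\lambda>0$. Since mass is lower semicontinuous, it suffices to find a Lipschitz cycle $T^\sharp$ with $\M(T^\sharp)\le(1+C\lambda)\M(T)$ such that $T-T^\sharp$ bounds an integral current of mass at most $C\lambda\M(T)$.

\medskip\noindent\textbf{Step 1: making $T$ flat in finitely many balls.}
Write $T=\sum a_i\cur{A_i}$, with disjoint sets $A_i$ contained in $\mathbb H$-regular submanifolds $\Sigma_i$. By the density theorem \cite[2.10.19]{Fed}, almost every $x\in A_i$ satisfies
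$$
\|T-a_i\cur{\Sigma_i}\|(B(x,t))=o(t^{m+1}).
$$
Let $T_{x,t}$ be the image of $T$ under $q\mapsto\delta_{1/t}(x^{-1}q)$. Apply Lemma \ref{levels} to the maps $q\mapsto f(x\delta_tq)/t$, where $f$ is a local equation of $\Sigma_i$. We find that, for $\|T\|$-almost every $x$, the currents $T_{x,t}$ and their total variations converge as $t\to0$ to $a\cur\Pi$ and $\|a\cur\Pi\|$. Here $a$ is a nonzero integer and $\Pi$ is a linear subspace of dimension $m$ that contains the center.

Apply Proposition \ref{local} and Remark \ref{extra} c) to the cycle $T_{x,t}-a\cur\Pi$, with $K=\overline B(e,1-4\lambda)$, $r=\lambda$ and $\eps=\lambda^2$. For small $t$ we get $P=0$, so that
$$
T_{x,t}-\partial S=T_{x,t}\res(\He\setminus U)+a\cur\Pi\res U-E .
$$
The currents $S$ and $E$ are supported in $B(e,1)$, and their masses are at most $C\lambda\|T_{x,t}\|(B(e,1))$. The right-hand side equals $a\cur\Pi$ in $B(e,1-4\lambda)$. The measure $\|\cur\Pi\|(B(e,s))$ is proportional to $s^{m+1}$. So, for small $t$, the right-hand side has mass at most $C\lambda\|T_{x,t}\|(B(e,1))$ in $\overline B(e,1)\setminus B(e,1-7\lambda)$, and at most $(1+C\lambda)\|T_{x,t}\|(B(e,1))$ in $\overline B(e,1)$.

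The measure $\|T\|$ is asymptotically doubling at almost every point. By Vitali's theorem \cite[2.8.17]{Fed}, finitely many disjoint closed balls $\overline B(x_i,t_i)$ of this kind, with $t_i\le1$, cover all of $\|T\|$ except for mass $\lambda\M(T)$. Put $B_i^k=B(x_i,(1-k\lambda)t_i)$. Making the above modification in each ball, we get an integral cycle $T'$ such that $T-T'$ bounds an integral current of mass at most $C\lambda\M(T)$, and
\begin{equation}\label{flattened}
\begin{gathered}
T'=a_i\cur{x_i\Pi_i}\ \text{ in }B_i^4,\qquad \M(T')\le(1+C\lambda)\M(T),\\
\|T'\|\Big(\He\setminus\bigcup_iB_i^7\Big)\le C\lambda\M(T).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 2: deforming and projecting back.}
Choose $\chi_i\in\D(B_i^4)$ with values in $[0,1]$ and equal to $1$ on $B_i^5$. From now on $\eps$ is small in terms of all the previous choices. By Theorem \ref{deform}, $T'=P+\partial S'$, where $P$ is a singular cycle and $\M(S')\le C\eps\M(T)$. By Remark \ref{extra} b) and \eqref{flattened}, we may assume that the cells within distance $C\eps$ of $\He\setminus\bigcup_iB_i^6$ contribute at most $C\lambda\eps^{-m-1}\M(T)$ to $|P|$.

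Let $v_i(q)\in\mathfrak h_1$ be the component of $x_i^{-1}q$ orthogonal to $\Pi_i$, and put
$$
u=\sum_i\chi_iv_i,\qquad g_t(q)=q\exp(-t\,u(q)),\qquad 0\le t\le1 .
$$
Where $\chi_i=1$, the map $g_1$ takes values in $x_i\Pi_i$. On the cells of $P$ we have $|u|\le C\eps$, by \eqref{flattened} and Theorem \ref{deform} iii).

Consider the left-invariant metric $|\xi|_\eps^2=|\xi_H|^2+\eps^{-2}\theta(\xi)^2$, where $\xi_H$ is the horizontal part of $\xi$. On the cells of $P$ we have $|du(\xi)|\le C|\xi|_\eps$ for small $\eps$, and
$$
dg_t(\xi)=\xi-t\,du(\xi)+t[u,\xi]-\tfrac{t^2}2[u,du(\xi)].
$$
It follows that $|dg_t(\xi)|_\eps\le C|\xi|_\eps$ and $|\partial_tg_t|_\eps\le C\eps$ there. For this metric a cell has volume at most $C\eps^m$. A unit covector of $E_0^m$ or $E_0^{m+1}$ is a multiple of $\theta$, so it has norm at most $C\eps$. Hence the image of a cell under $g_1$ has mass at most $C\eps^{m+1}$, and its track under the homotopy has mass at most $C\eps^{m+2}$.

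Let $T^\sharp$ be the Lipschitz cycle $g_1(P)$. By Lemma \ref{stokes} and the preceding estimates, $T'-T^\sharp$ bounds an integral current of mass at most $C\eps\M(T)$.

In $B_i^6$, the Euclidean cycle $T^\sharp$ is supported in $x_i\Pi_i\cap B_i^6$. This set is connected, being star-shaped for the dilations centered at $x_i$. By the Euclidean constancy theorem, $T^\sharp=a_i'\cur{x_i\Pi_i}$ in $B_i^6$ for some integer $a_i'$. Since $T^\sharp\to T'$ weakly as $\eps\to0$, we have $a_i'=a_i$ for small $\eps$. Outside $\bigcup_iB_i^6$, the mass of $T^\sharp$ is at most $C\eps^{m+1}\cdot\lambda\eps^{-m-1}\M(T)$. Therefore
$$
\M(T^\sharp)\le\M(T')+C\lambda\M(T)\le(1+C\lambda)\M(T).\qed
$$

\section{Proof of Theorem \ref{contact}}\label{proofcontact}

If $E_0^h$ is viewed, for $h\le n$, as a quotient by $\mathcal I$, then Rumin's complex is invariant under contact diffeomorphisms \cite{Rumin}. Such a diffeomorphism $\psi$ also preserves elementary currents. This is clear for $m\le n$ and for $m=N$. For $n<m<N$, the identity
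$$
\psi_\#\cur{\{f=0\}}=\pm\cur{\{f\circ\psi^{-1}=0\}}
$$
holds for smooth $f$. It passes to the limit by Lemma \ref{levels}, and it can then be restricted to Borel sets. So locally integral currents are defined on $M$ by means of Darboux charts. Those of dimension $N-h$ form a sheaf $\mathcal F^h$.

\medskip\noindent\textbf{Proof of i).}
We show that $(\mathcal F^*,\partial)$ is a soft resolution of the constant sheaf $\Z$.

A closed section of $\mathcal F^0$ is an integer-valued function with vanishing horizontal gradient, so it is locally constant. Let $T$ be a closed section of $\mathcal F^h$, $h\ge1$, near a point $x$. Apply Proposition \ref{local} in a chart, with $K=\{x\}$, and use Remark \ref{extra} a). Then $R=0$, and $E$ and $P$ vanish near $x$. So $T=\partial S$ near $x$, with $S$ integral. This proves exactness.

Softness is a local property \cite[II.3.4]{God}. Let $T$ be a section of $\mathcal F^h$ near a compact subset $K$ of a chart. The current $T\res U+E$ of Proposition \ref{local} is integral, has compact support in the chart, and equals $T$ near $K$. So $\mathcal F^h$ is soft.

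The compactly supported sections of a soft resolution compute cohomology with compact supports \cite[II.4]{God}. By Poincar\'e duality, $H_c^{N-m}(M;\Z)\cong H_m(M;\Z)$.

\medskip\noindent\textbf{Proof of ii).}
In this part the constants may depend on $M$. Cover $M$ by compact sets $K^1,\dots,K^L$, each in a Darboux chart. Choose $r$ so that $K^i_{4r}$ lies in the chart for each $i$. On these sets, the mass in $M$ is comparable to the mass in the chart.

Put $T_0=T$. Suppose that $T_{i-1}$ is an integral cycle with $\M(T_{i-1})\le C\M(T)$. Apply Proposition \ref{local} to it, with $K=K^i$ and $\eps^{\ell(m)}=C_i\M(T)$. We take $C_i$ so large that $|P|<1$. This value of $\eps$ is allowed if $\M(T)$ is small. Then $P=R=0$, and we get an integral current $S_i$ with $\M(S_i)\le C\M(T)^{\ell(m+1)/\ell(m)}$ such that
$$
T_i:=T_{i-1}-\partial S_i=T_{i-1}\res(M\setminus U)-E .
$$
The cycle $T_i$ has mass at most $C\M(T)$ and vanishes in the interior of $K^i_{r/2}$. Its support lies within distance $C\M(T)^{1/\ell(m)}$ of $\spt T_{i-1}$. If $\M(T)$ is small enough, the later steps cannot bring the support back to $K^i$. Hence $T_L=0$, and $T=\partial(S_1+\dots+S_L)$.\qed

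\section{Final remarks}\label{final}

The flat norm used in \cite{JP} allows real currents as fillings. For integral currents, integral fillings suffice.

\begin{corollary}
Let $T_i$ and $T$ be integral $m$-currents supported in a fixed compact subset of $\He$. Suppose that $\M(T_i)+\M(\partial T_i)$ is bounded and that $T_i\to T$ weakly. Then $T_i-T=R_i+\partial S_i$, with $R_i$ and $S_i$ integral and $\M(R_i)+\M(S_i)\to0$.
\end{corollary}

\begin{proof}
Fix $\eps\in(0,1)$. Apply Proposition \ref{local} to $T_i-T$, with $K$ the given compact set and $r$ large, so that $E=0$. By Remark \ref{extra} c), we may take $P=0$ for large $i$. Then $\M(R)+\M(S)\le C\eps\,\sup_i\big(\M(T_i-T)+\M(\partial T_i-\partial T)\big)$. A diagonal argument concludes the proof.
\end{proof}

The correction $E$ in Proposition \ref{local} cannot be dropped when $m=n+1$. In $\mathbb H^1$, a smooth surface has a Rumin boundary of finite mass only if its boundary curve is horizontal \cite{JP}. So the restriction of a vertical plane to a ball is not normal. The proposition repairs this defect by adding a current of arbitrarily small mass, arbitrarily close to the cut.

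Our constants depend on the chains $z$ and $w$. The best constants in Theorem \ref{iso} are not addressed here.

\begin{thebibliography}{99}

\bibitem{AC} C. Ackermann and G. Canarecci, \emph{A note on the slicing of $(k+1)$-currents in the Heisenberg group $\mathbb H^n$ in the case $k=n$}, arXiv:2605.02694.

\bibitem{BFP} A. Baldi, B. Franchi and P. Pansu, \emph{Gagliardo--Nirenberg inequalities for differential forms in Heisenberg groups}, Math. Ann. 365 (2016).

\bibitem{BFP2} A. Baldi, B. Franchi and P. Pansu, \emph{Poincar\'e and Sobolev inequalities for differential forms in Heisenberg groups and contact manifolds}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{BWY} G. Basso, S. Wenger and R. Young, \emph{Undistorted fillings in subsets of metric spaces}, Adv. Math. 423 (2023).

\bibitem{Can} G. Canarecci, \emph{Sub-Riemannian currents and slicing of currents in the Heisenberg group $\mathbb H^n$}, J. Geom. Anal. 31 (2021).

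\bibitem{CM} F. Corni and V. Magnani, \emph{Area formula for regular submanifolds of low codimension in Heisenberg groups}, arXiv:2002.01433.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).

\bibitem{FP} B. Franchi and P. Pansu, \emph{Currents in Heisenberg groups}, arXiv:2511.18895.

\bibitem{FSSC96} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Meyers--Serrin type theorems and relaxation of variational integrals depending on vector fields}, Houston J. Math. 22 (1996).

\bibitem{FSSC} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{Regular submanifolds, graphs and area formula in Heisenberg groups}, Adv. Math. 211 (2007).

\bibitem{GN} N. Garofalo and D.-M. Nhieu, \emph{Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces}, Comm. Pure Appl. Math. 49 (1996).

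\bibitem{God} R. Godement, \emph{Topologie alg\'ebrique et th\'eorie des faisceaux}, Hermann, 1958.

\bibitem{Gromov} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem{JP} A. Julia and P. Pansu, \emph{Flat compactness of normal currents, and charges in Carnot groups}, arXiv:2303.02012.

\bibitem{KSC} B. Kirchheim and F. Serra Cassano, \emph{Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 3 (2004).

\bibitem{Orr} G. Orriols, \emph{Existence and partial regularity of Legendrian area-minimizing currents}, arXiv:2406.09378.

\bibitem{Pansu} P. Pansu, \emph{Une in\'egalit\'e isop\'erim\'etrique sur le groupe de Heisenberg}, C. R. Acad. Sci. Paris 295 (1982).

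\bibitem{Rumin} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem{Vit} D. Vittone, \emph{Lipschitz graphs and currents in Heisenberg groups}, Forum Math. Sigma 10 (2022); numbering as in arXiv:2007.14286.

\bibitem{WY} S. Wenger and R. Young, \emph{Lipschitz extensions into jet space Carnot groups}, Math. Res. Lett. 17 (2010).

\bibitem{White} B. White, \emph{The deformation theorem for flat chains}, Acta Math. 183 (1999).

\bibitem{Young1} R. Young, \emph{Filling inequalities for nilpotent groups through approximations}, Groups Geom. Dyn. 7 (2013).

\bibitem{Young2} R. Young, \emph{High-dimensional fillings in Heisenberg groups}, J. Geom. Anal. 26 (2016).

\end{thebibliography}

\end{document}
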